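\documentclass[12pt]{elsarticle}
\usepackage{mathrsfs,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\d{{\rm d}}
\def\W{{\mathscr W}}
\def\OO{{\mathscr O}}
\def\KK{{\mathscr K}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}
\begin{frontmatter}
\title{Generic ergodicity of particle systems with central pair forces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove Boltzmann's ergodic hypothesis for generic continuous central
forces. Consider $N$ identical Newtonian particles in a periodic box of
dimension $d\ge3$, interacting through a pair potential $V_0+w$ summed
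over periodic images, where $V_0$ is of Lennard-Jones type. We show that
for a residual set of radial perturbations $w$ in a weighted $C^1$ space,
and for every $N\ge3$, the flow is defined almost everywhere and, after
removal of the center of mass, is ergodic on each component of almost
every energy surface. The same holds in the little H\"older spaces
$C^{1,\beta}$ with $\beta<1/2$. The proof uses explicit oscillatory
perturbations that act at the turning points of the interparticle distances.
\end{abstract}
\end{frontmatter}

\section{Introduction}

The ergodic hypothesis asserts that time averages in an isolated system of
particles agree with microcanonical averages. For hard balls on a torus it
was established by a long program that began with Sinai \cite{Si}, see
Sim\'anyi \cite{Sim}. Much less is known when the particles interact
through a potential. Kubo \cite{Ku} and Donnay and Liverani \cite{DL}
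found ergodic examples with two degrees of freedom, corresponding to two
particles in the plane. Donnay \cite{Do} showed that smooth potentials can
produce elliptic islands, and Rom-Kedar and Turaev \cite{RT} found stable
motions of any number of repelling particles in a container at all high
energies. Lykov and Malyshev \cite{LM} ask for smooth pair interactions
that are ergodic for all large $N$, and report that they know of no
example. We are not aware of an earlier example even with merely
continuous forces.

A second line of work concerns generic systems. Ergodicity is generic for
volume-preserving homeomorphisms by Oxtoby and Ulam \cite{OU}, and for
volume-preserving $C^1$ diffeomorphisms by a recent theorem of Tang and Li
\cite{TL}. It fails for generic smooth Hamiltonians by Markus and Meyer
\cite{MM}. The positive results depend on perturbations supported in small
balls of phase space. These are not available for a gas with central
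forces, where we may change only one function of one variable, and every
pair of particles feels the change.

Fix $d\ge3$ and a finite sum $V_0(r)=\sum c_kr^{-p_k}$ in which all
$p_k>d$ and the most singular term is positive. An example for $d=3$ is the
Lennard-Jones potential $r^{-12}-r^{-6}$. Fix $0\le\beta<1/2$ and $m>d$,
and let $\W$ be the completion of $C_c^\infty[0,\infty)$ in the norm
$$
\|w\|=\sup_{r\ge0}\,(1+r)^m\|w\|_{C^{1,\beta}[r,r+1]},
$$
where $C^{1,0}$ means $C^1$. For $N$ particles in $\R^d/\Z^d$ put
\begin{equation}\label{ham}
H_w=\tfrac12|p|^2+U_w(q),\qquad
U_w(q)=\sum_{i<j}\ \sum_{z\in\Z^d}(V_0+w)\big(|q_i-q_j-z|\big).
\end{equation}
We always set the total momentum to zero and identify configurations that
differ by a common translation.

\begin{theorem}\label{main}
There is a residual, and hence dense, set $\W_*\subseteq\W$ such that for
every $w\in\W_*$ and every $N\ge3$ the following hold.
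\begin{itemize}
\item[\rm(i)] Hamilton's equations for \eqref{ham} have a unique global
solution for almost every initial condition, and the resulting flow
preserves Lebesgue measure.
\item[\rm(ii)] For almost every energy $E$, the flow is ergodic for the
microcanonical measure over each connected component of $\{U_w<E\}$.
\end{itemize}
\end{theorem}

The mechanism is as follows. A ripple $s^{3/2-\eps}\cos(r/s)$ in the
potential has little effect until some distance passes through an extremum.
It then delivers a kick of size $s^{1-\eps}$, much larger than its
wavelength $s$. As a result, an invariant function that is regular at scale
$s$ is also regular at scale $s^{1-\eps}$, and finitely many ripples carry
regularity up to scale one. To start this induction we show that the finest
ripple behaves like noise for a long time.

Quasi-random kicks are familiar from scattering on resonances, see
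Neishtadt and Vasiliev \cite{NV}, Dolgopyat \cite{Dol} and Blumenthal,
De Simoi and Zhang \cite{BDZ}. The cells of Section~\ref{phasesec} are a
version of the standard pairs used in the last two papers. Treating large
kicks as constraints is the anti-integrable idea of Aubry and Abramovici
\cite{AA}. A cascade of scales is used for the passive scalar equation by
Armstrong and Vicol \cite{AV}.

After fixing notation in Section~\ref{prelim}, we study the turning points
of analytic systems in Section~\ref{turnsec} and define the perturbation in
Section~\ref{pertsec}. Section~\ref{phasesec} treats the finest ripple and
Section~\ref{regsec} carries out the induction on scales.
Theorem~\ref{main} is proved in Section~\ref{bairesec}. Some elementary
measure estimates are collected in Appendix A.

\section{Preliminaries}\label{prelim}

Fix $N\ge3$. Reduced momenta belong to
$X=\{q\in(\R^d)^N:\sum q_i=0\}$, which has dimension $D=d(N-1)$. Reduced
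positions belong to a torus covered by $X$, and we lift trajectories to
$X$. Write $\pi_{ij}q=q_i-q_j$ and $v_{ij}=\pi_{ij}p$. For a label
$c=(i,j,z)$ with $i<j$ put $r_c(q)=|\pi_{ij}q-z|$. At bounded energy the
$r_c$ are bounded below and the momenta are bounded. With $\omega=p/|p|$,
the microcanonical measure is $|p|^{D-2}\,\d q\,\d\omega$.

\begin{definition}
An \emph{event} on a trajectory is a time and a label $c$ for which
$\dot r_c=0$. Its \emph{radius} is $r_c$ and its \emph{gradient} is
$g=\nabla r_c$, so that $g\perp p$. It is \emph{nondegenerate} if
$\ddot r_c\ne0$.
\end{definition}

We need the method of stationary phase in low regularity.

\begin{lemma}\label{stat}
Let $1/3<\alpha<1$ and let $\dot r$ be bounded in $C^{1,\alpha}$. Suppose
that the length of an interval $I$ and the Lipschitz norm of $\phi$ are at
most $1/\eta$, and that $|\dot r|+|\ddot r|\ge\eta$ on $I\cap\supp\phi$.
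Then for $0<s\le1$ the function $\phi e^{ir/s}$ has on $I$ a primitive
$$
\sum_k{\bf1}_{t>t_k}\,\phi(t_k)\Big(\frac{2\pi s}{|\ddot r(t_k)|}\Big)^{1/2}
e^{i(r(t_k)/s\pm\pi/4)}+\rho(t),
$$
where the $t_k$ are the zeros of $\dot r$ in $I\cap\supp\phi$, the sign is
that of $\ddot r(t_k)$, and
$$
\|\rho\|_\infty\le C\eta^{-C}s^{1/2},\qquad
\|\rho\|_2\le C\eta^{-C}s^{(1+\alpha)/2}.
$$
The second bound also holds pointwise at distance $\eta$ from the zeros of
$\dot r$ in $\supp\phi$.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small. Use a partition of unity at scale
$\eta^3$. On a piece where $|\dot r|\ge\eta^4$, one integration by parts
gives $O(\eta^{-C}s)$. Any other piece that meets $I\cap\supp\phi$ lies
near a zero $t_k$ of $\dot r$, and $|\ddot r|\ge\eta/2$ there. Use the
coordinate $x$ given by $r-r(t_k)=\pm x^2/2$. Since
$\dot r^2-2(r-r(t_k))\ddot r=O(|t-t_k|^{2+\alpha})$, the new amplitude
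$\psi$ satisfies $|\psi'|\le C\eta^{-C}|x|^{\alpha-1}$. The constant
$\psi(0)$ gives a Fresnel integral, which is the stated jump plus
$O(|\psi(0)|\min(s^{1/2},s/|x|))$. For $\psi-\psi(0)$, estimate directly on
$|x|\le s^{1/2}$ and integrate by parts elsewhere. This gives
$O(\eta^{-C}s^{(1+\alpha)/2})$.
\end{proof}

For a function on an interval of length at most one, let $\|\cdot\|_*$ be
the sum of its $L^2$ norm and the norms of its two endpoint values. The
next lemma uses the quasi-derivative of Sturm--Liouville theory \cite{SS}.

\begin{lemma}\label{lin}
Let $\ddot\xi=-\dot B\xi+\dot G$ on $[0,T]$, with $T\le1$ and $\|B\|_*$
bounded. Then
$$
\sup|\xi|+|\dot\xi(T)|\le C\big(|\xi(0)|+|\dot\xi(0)|+\|G\|_*\big).
$$
Replacing $B$ by another such $B'$ changes $\xi$ and $\dot\xi(T)$ by at
most $C\|B-B'\|_*$ times the right-hand side.
\end{lemma}

\begin{proof}
With $\zeta=\dot\xi+B\xi-G$ we obtain
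\begin{equation}\label{quasi}
\dot\xi=\zeta-B\xi+G,\qquad\dot\zeta=B(\zeta-B\xi+G).
\end{equation}
The coefficients are bounded in $L^1$, so Gronwall's inequality applies.
\end{proof}

\section{Turning points of analytic systems}\label{turnsec}

In Sections~\ref{turnsec}--\ref{regsec} we fix a function $w$ which is the
convolution of a Gaussian with an element of $C_c^\infty(\R)$. Such
functions are dense in $\W$, and $U=U_w$ is real analytic away from
collisions. Let $E$ be a regular value of $U$. Let $\Sigma$ be the energy
surface, $\Phi_t$ the flow and $\mu$ the microcanonical measure.

A family of events on one orbit \emph{spans} if the kick vectors $(0,g)$,
transported to a common point by $D\Phi_t$, span $T\Sigma$ modulo the flow
direction. By symplectic duality, this means that every Jacobi field $\xi$
tangent to $\Sigma$, with $g\cdot\xi=0$ at these events, is a constant
multiple of $p$.

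Let $R=(R_0,\dots,R_n)$ be an increasing sequence of positive integers. An
event is \emph{strong} if its radius lies in $[R_0,R_n]$, and it has
\emph{level} $j$ if its radius lies in $(R_{j-1},R_j)$.

\begin{definition}
A \emph{ladder} is a compact orbit segment of duration at most one, on
which some linear coordinate of $p$ is positive, such that
\begin{itemize}
\item[\rm(L1)] its strong events are nondegenerate, occur at distinct
interior times and have non-integer radii; and
\item[\rm(L2)] for $1\le j\le n$, in each of the intervals into which the
events of level less than $j$ divide the segment, the events of level $j$ span.
\end{itemize}
\end{definition}

The set $\OO_R$ of points whose orbit contains a ladder is open. We show
that it is large and nearly connected.

Put $\tilde V(x)=\sum_z(V_0+w)(|x-z|)$. Let $\Sigma_0\subset\Sigma$ be the
open set on which, for all distinct $i,j,k$,
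\begin{itemize}
\item[(R1)] $\Hess U$ and $\Hess\tilde V(q_k-q_i)-\Hess\tilde V(q_k-q_j)$
are invertible;
\item[(R2)] $v_{ij}\wedge\dot v_{ij}\ne0$; and
\item[(R3)] $v_{ij}\wedge v_{ik}\ne0$.
\end{itemize}
Call a subset of $\Sigma$ \emph{thin} if it lies in a countable union of
submanifolds of codimension at least two. By transversality, removing a thin
set from a connected open set leaves it path connected.

\begin{lemma}\label{thin}
The set $Z_0$ of points whose orbits never meet $\Sigma_0$ is closed and thin.
\end{lemma}

\begin{proof}
Let $P$ be the analytic set of configurations at which (R1) fails or some
$\dot v_{ij}=-\pi_{ij}\nabla U$ vanishes. We claim that $P$ is a proper
subset of the connected space of collision-free configurations. As $x\to0$,
the gradient of $\tilde V$ tends to infinity and all singular values of
$\Hess\tilde V(x)$ are comparable to $|x|^{-b}$, where $b=2+\max p_k$.
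This deals with all the conditions except the one on $\Hess U$. For that
one use the coordinates $x_k=q_k-q_{k-1}$ and take
$|x_N|\ll\dots\ll|x_2|\ll1$. The $k$th diagonal block is asymptotic to
$(N-k+1)\Hess\tilde V(x_k)$, and the block $(k,l)$ with $k<l$ is
$O(|x_k|^{-b})$. After multiplying each block by $(|x_k||x_l|)^{b/2}$, the
off-diagonal blocks tend to zero. This proves the claim.

Since $d\ge3$, the set of points not over $P$ at which (R2) or (R3) fails
is thin. An orbit in $Z_0$ either meets this set at a rational time or stays
over $P$. In the second case either $q$ lies in a stratum of $P$ of
codimension at least two, or $p$ is tangent to a hypersurface stratum. Both
conditions define thin sets. Closedness is clear.
\end{proof}

Let $\KK\subset\Sigma_0$ be a finite union of closed coordinate balls.
Take $h_1>0$ so small that orbits from $\KK$ stay in $\Sigma_0$ on
$[0,h_1]$ and keep one coordinate of $p$ positive. Considering only events
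of radius at least $R_0$, we call a time \emph{bad} of
\begin{itemize}
\item type $1$ if it carries a degenerate event, or events of two different pairs;
\item type $2_{ij}$ if it carries two events of the pair $ij$;
\item type $3$ if it carries an event of integer radius.
\end{itemize}

\begin{lemma}\label{bad}
If $h_1$ is small enough, $0<h_0<h_1$ and $R_0\ge h_0^{-2}$, then the set of
$x\in\KK$ that have two bad times of the same type in $[0,h_1]$, at least
$h_0$ apart, is thin.
\end{lemma}

\begin{proof}
For fixed labels the set is subanalytic. If it is not thin, it contains a
hypersurface $Y$ on which the bad times $t_1<t_2$ are smooth functions of
$x$. At each $t_l$ take a nontrivial combination of the differentials of the
defining equations that annihilates the flow direction. It annihilates
$D\Phi_{t_l}(TY)$. Its Hamiltonian vector $(\xi_l,\zeta_l)$ is tangent to
$\Sigma$, is nonzero, satisfies $\xi_l\perp p$, and has the following form.

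For type $1$ we use $\d\dot r_c$ if the event is degenerate, and a
combination of $\d\dot r_c$ and $\d\dot r_{c'}$ otherwise. Gradients of
different pairs are uniformly independent and $\Hess r_c=O(1/R_0)$, so
$|\zeta_l|\le C|\xi_l|/R_0$. For type $2_{ij}$ the equations are
$(\pi_{ij}q-z)\cdot v_{ij}=0$ and $(z-z')\cdot v_{ij}=0$, so $\xi_l$ and
$\zeta_l$ lie in the range $X_{ij}$ of $\pi_{ij}^T$. For type $3$ we use
$\d r_c$, so $\xi_l=0$.

Both covectors define the hyperplane $TY$, so the two vectors are
proportional modulo the flow. Normalize the first and put $h=t_2-t_1$.
After scaling the second, there is $\lambda=O(h)$ with
$$
\xi_2=\xi_1+h\zeta_1+\lambda p+O(h^2),\qquad
\zeta_2=\zeta_1-h\Hess U\,\xi_1-\lambda\nabla U+O(h^2).
$$
From $\xi_2\perp p(t_2)$ and $\xi_1\cdot\nabla U=-\zeta_1\cdot p$ we get
$2h\,\zeta_1\cdot p+\lambda|p|^2=O(h^2)$.

For type $1$ we have $\zeta_l=O(h^2)$, so $\lambda=O(h^2)$ and
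$\Hess U\,\xi_1=O(h)$, contrary to (R1). For type $2_{ij}$, (R3) gives
$p\notin X_{ij}$, so $\lambda=O(h^2)$. Here $\zeta_1$ is a multiple of
$\pi_{ij}^Tv_{ij}$, and therefore $\zeta_1=O(h)$. It follows that
$\Hess U\,\xi_1$ is within $O(h)$ of $X_{ij}$. Looking at the component of a
third particle contradicts (R1). For type $3$ we have $\zeta_1\perp p$, and
$\xi_2=0$ is impossible.
\end{proof}

\begin{lemma}\label{span}
Let $\gamma>0$ and $R'>0$. For all large $R''$, for every $x\in\KK$ and every
interval of length $\gamma$ in $[0,h_1]$, the events in that interval with
radii in $(R',R'')$ span.
\end{lemma}

\begin{proof}
Let $e$ be a unit vector with $e\cdot v_{ij}(t)=0$ and
$e\cdot\dot v_{ij}(t)\ne0$. If $z\to\infty$ and $-z/|z|\to e$, then
$\dot r_c\to e\cdot v_{ij}$ in $C^1$. Hence there are nondegenerate events
with times tending to $t$ and gradients tending to $\pi_{ij}^Te$.
Suppose that a Jacobi field $\xi$ satisfies $g\cdot\xi=0$ at all
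nondegenerate events of radius greater than $R'$ in an open interval. By
(R2), $\pi_{ij}\xi$ is parallel to $v_{ij}$ throughout. By (R3),
$\xi=\phi p$ for a scalar function $\phi$. The Jacobi equation becomes
$\ddot\phi p+2\dot\phi\dot p=0$, so $\phi$ is constant by (R2). Thus
finitely many nondegenerate events span. This is an open condition, and
compactness finishes the proof.
\end{proof}

\begin{proposition}\label{ladders}
Let $\Sigma'$ be a component of $\Sigma$. Let $\Delta(R)$ be the
$\mu\times\mu$ measure of the set of pairs of points of $\Sigma'$ that do not
lie in a common component of $\OO_R$. Then for every $n$
$$
\lim_{R_0\to\infty}\ \limsup_{R_1\to\infty}\cdots\limsup_{R_n\to\infty}\Delta(R)=0.
$$
\end{proposition}

\begin{proof}
By Lemma~\ref{thin} there is a connected open set $O$ of nearly full
measure with compact closure in $\Sigma'\setminus Z_0$. Choose $\KK$ and
finitely many times $t_l$ such that the sets $\Phi_{-t_l}\KK$ cover $O$.
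Let $b$ be the number of types. Place $(n+1)b+1$ closed intervals of length
$h_0$ in $[0,h_1]$, at least $h_0$ apart, and let $R_0\ge h_0^{-2}$.
Almost every two points of $O$ are joined by a path in $O$ whose images under
the $\Phi_{t_l}$ avoid the thin set of Lemma~\ref{bad}. Let $\KK'$ be the
part of these images that lies in $\KK$.

For $x\in\KK'$, at most $b$ of the intervals contain a bad time. Given $R_j$,
compactness of $\KK'$ therefore yields $\gamma_j>0$ such that, for each
$x\in\KK'$, the events with radii in $[R_0,R_j]$ are $\gamma_j$-separated on
all but $b$ intervals. Put $\gamma_0=h_0/2$. Take $R_1,\dots,R_n$
successively so large that the events of level $j$ span on every interval of
length $\gamma_{j-1}/2$, using Lemma~\ref{span}. Each $x\in\KK'$ has an
interval with no bad time on which all $n$ separation properties hold. The
segment from just after its first event of level one to just before its last
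is a ladder. Hence the path lies in $\OO_R$. The result follows from
Fatou's lemma.
\end{proof}

\section{The perturbation}\label{pertsec}

Fix $0<\eps\le1/100$ with $\alpha:=1/2-\eps>\beta$. For small $s>0$ and
$1\le j\le n$ put
$$
s_j=s^{(1-\eps)^{n-j}},\qquad a_j=s_j^{1-\eps},\qquad K_j=a_j/s_j.
$$
Thus $a_j=s_{j-1}$ for $j\ge2$. Write $a=a_n$, $K=K_n$ and
$\Lambda=K^{\eps/10}$, so that $K_{n-1}=K\Lambda^{-10}$. We also use the
parameters
\begin{equation}\label{params}
M\ll\delta^{-1}\ll\tau^{-1}\ll R_*\ll\eta^{-1}\ll\Lambda,
\end{equation}
each of which is a sufficiently large fixed power of the preceding one. We
round $M$ and $R_*$ to integers. These powers, and all exponents denoted by
$C$, depend only on $d,N,\eps$ and $m$. Multiplicative constants in
$\lesssim$ and $O(\cdot)$ may depend on anything except $s$. In particular
$M$ is a power of $1/s$ that does not depend on $n$, $R$ or $E$. We may
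therefore fix $n\ge2$ so that
\begin{equation}\label{choosen}
M^{-1/4}=o(a_1)\qquad\hbox{as}\qquad s\to0.
\end{equation}

Let $\chi_j(r)=(r-R_0)_+^4(R_j-r)_+^4$. Let $\chi_*$ be a translate of a
fixed $C^3$ function, equal to one for $r\le R_*$ and comparable to
$(R_*+1-r)_+^4$ for $r\ge R_*$. Define
$$
W^s=\sum_{j=1}^nW_j+W_*,\qquad
W_j=s_j^{1+\alpha}\chi_j(r)\cos\frac r{s_j},\qquad
W_*=\frac\Lambda K\,s^{1+\alpha}\chi_*(r)\cos\frac rs .
$$
The weak, long-range term $W_*$ will make almost all trajectories
hyperbolic for a time $M$. We have $W^s\to0$ in $\W$. Trajectories of
$H^s=H_{w+W^s}$ have accelerations bounded in $C^\alpha$, and on bounded time
intervals they converge in $C^2$ to those of $H_w$. The \emph{phases} of an
event are $\theta_j=r_c/s_j\pm\pi/4$ modulo $2\pi$, with the sign of
$\ddot r_c$. We write $\theta=\theta_n$.

Let $\mu_s$ be Lebesgue measure on the shell $\{E\le H^s\le E+s\Lambda\}$
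divided by $s\Lambda$. It is invariant and converges weakly to $\mu$. Call a
point of the shell \emph{typical} if its trajectory has the following
properties on $[-1,M+1]$:
\begin{itemize}
\item[(T1)] $|v_{ij}\wedge v_{ik}|\ge\delta$ for distinct $i,j,k$;
\item[(T2)] $|\dot r_c|+|\ddot r_c|$ is at least $\delta$ when $r_c\le R_n+1$,
and at least $\eta$ when $r_c\le R_*+2$;
\item[(T3)] the events of radius at most $R_*+2$ are $\eta$-separated in time
from each other and from $0$, and satisfy $|\cos\theta|\ge\eta$ and
${\rm dist}(r_c,\Z)\ge\eta$;
\item[(T4)] for every interval of length $\tau$, every $t$ in it and every
$\zeta\perp p(t)$, the interval contains an event of radius at most $R_*$ with
$|g\cdot\zeta|\ge\delta^2|\zeta|$; and
\item[(T5)] the times of strong events are at least $\eta h$ from $h\Z$, where
$h=1/\lceil s^{-3/4}\rceil$, and the energy is at least $\eta s\Lambda$ from the
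ends of the shell.
\end{itemize}
The following estimate is proved in Appendix A.

\begin{lemma}\label{typical}
The points that are not typical have $\mu_s$-measure $O(1/M)$.
\end{lemma}

Now fix a ladder, and choose orthonormal coordinates on $X$ so that $q^1$
increases along it. Place a section $S_k=\{q^1={\rm const}\}$ at each end and
between each two consecutive strong events. As coordinates on $S_k$ use the
energy and the remaining positions and momenta $y\in\R^{2D-2}$. The flux of
$\mu_s$ is $\d\nu=\d y\,\d H^s/(s\Lambda)$, and the transition map $F$ of
$H^s$ between consecutive sections preserves $\nu$.

We work in small balls about the ladder. They do not depend on $s$ and may
be shrunk finitely many times. We suppress the energy in our notation. A
point of a section is called typical if (T2) holds during its passage along
the ladder. By Lemma~\ref{typical} the other points have $\nu$-measure
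$O(1/M)$. Put $\rho_n=s\Lambda^2$ and $\rho_j=s_j$ for $j<n$.

\begin{lemma}\label{trans}
Let $F$ be the transition across an event of level $l$.
\begin{itemize}
\item[\rm(a)] Let $j\le l$ and let $y^0$ be typical. There are an affine map
$L$ and a vector $Y$, with $Y=0$ if $j<l$, such that
$$
F(y)=Ly+a_j\sin\theta_j(y)\,Y+O(\rho_j)
$$
for typical $y$ with $|y-y^0|\lesssim a_j$. The linear part of $L$ is within
$o(1)$ of the derivative of the unperturbed transition at $y^0$. If $j=l$,
then $Y$ is within $o(1)$ of a multiple of the unperturbed transported kick
vector, with a factor bounded above and below. If $j=l<n$, then
$\theta_j(y)$ is within $o(1/K_j)$ of an affine function whose gradient has
size comparable to $1/s_j$.
\item[\rm(b)] For typical $y,y'$ with $|y-y'|\le a$,
$$
|F(y)-F(y')|\lesssim K_{n-1}\big(|y-y'|+s\Lambda^2\big)+a\,|\theta(y)-\theta(y')|.
$$
\end{itemize}
By time reversal the same statements hold for $F^{-1}$.
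\end{lemma}

\begin{proof}
Let $t_0$ be the time of the strong event and put
$c_j=\chi_j(r_c)(2\pi/|\ddot r_c|)^{1/2}$ there. By (L1),
Lemma~\ref{stat} applies to $W_j$ with a constant in place of $\eta$. The
force and the Hessian due to $W_j$ therefore have the primitives
\begin{equation}\label{prims}
a_jc_j\sin\theta_j\,g\,{\bf1}_{t>t_0}+O(s_j^{6/5}),\qquad
-K_jc_j\cos\theta_j\,g\otimes g\,{\bf1}_{t>t_0}+O(s_j^{1/5}),
\end{equation}
with errors measured in $\|\cdot\|_*$. Pointwise these primitives are
$O(a_j)$ and $O(K_j)$, and if $j<l$ the error bounds hold uniformly. All this
remains true along convex combinations of trajectories. Along a typical
trajectory the force due to $W_*$ has a primitive which is uniformly
$O(\eta^{-C}s\Lambda)=O(s\Lambda^2)$.

The difference $\xi$ of two trajectories satisfies
$\ddot\xi=-\dot B\xi+\dot G$. Here $\dot B$ is the Hessian due to $V_0+w$ and
the $W_i$ with $i<j$, averaged over the convex combinations of the two
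trajectories, and $\dot G$ is the difference of the remaining forces.

(a) In this case $B=O(1)$ and $G=O(a_j)$ uniformly. By \eqref{quasi},
$\xi$ and $\dot\xi$ are $O(a_j)$, and so is the difference of the event times.
Let $B^0$ be the primitive of the same Hessian along the trajectory of $y^0$.
Terms with $s_i\ge a_j^{1/4}$ contribute $O(s_i^{-2}a_j)$ to $B-B^0$, and the
others contribute $O(s_i^{1/5})$. Hence $B-B^0=O(a_j^{1/20})$. By
\eqref{prims}, and since $a_{j+1}=s_j$ when $j<n$,
$$
G=a_j\big(\sin\theta_j(y)-\sin\theta_j(y^0)\big)c_j\,g\,{\bf1}_{t>t_0}+O(\rho_j)
$$
in $\|\cdot\|_*$, with $c_j,g,t_0$ those of $y^0$. Lemma~\ref{lin} gives the
formula at a fixed time, since $a_j^{21/20}=o(s_j/K_j)$. Passing between fixed
times and sections is affine up to $O(a_j^{1+\alpha}+s\Lambda)$. The
statements about $L$ and $Y$ hold because $B^0$ is within $o(1)$ of its
unperturbed counterpart.

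On the interval ending at $t_0$, the jumps in \eqref{prims} contribute only
$O(a_j^{3/2})$ to $\|G\|_2$. By \eqref{quasi}, $\xi(t_0)$ is therefore affine
in $y$ up to $O(a_j^{21/20}+s\Lambda^2)$, and so is the radius of the event.
For $j<n$ this error is $o(s_j/K_j)$, because $s_j/K_j\ge s\Lambda^{10}$.
The unperturbed radius has nonzero differential on the section, since the
kick vector is not parallel to the flow.

(b) Take $j=n$ and work up to the first time at which
$|\xi|+|\dot\xi|=s^{1/2}$. Until then any strong event of a convex combination
occurs within $O(s^{1/2})$ of $t_0$. By \eqref{prims}, $B$ is a jump of size
$O(K_{n-1})$ at $t_0$ plus a term bounded in $L^2$. Likewise $G$ is a jump of
size $O(a|\theta(y)-\theta(y')|)$ at $t_0$ plus $O(s\Lambda^2)$. Use
\eqref{quasi} with the jump removed from $B$. Before $t_0$ we get
$|\xi|+|\zeta|\lesssim|y-y'|+s\Lambda^2$. At $t_0$ the variable $\zeta$ jumps by
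$O(K_{n-1}|\xi(t_0)|)$. After $t_0$ we get the bound in (b) for
$|\xi|+|\zeta|$. In particular $|\dot\xi|\lesssim K^2a=o(s^{1/2})$, so the
stopping time is never reached.
\end{proof}

\section{Independence of the finest phase}\label{phasesec}

We now show that an invariant function carries almost no information about
$\theta$. Let $x$ be typical, let $T\in h\Z\cap[1/2,M]$, and suppose that the
trajectory of $x$ has a strong event in $[T+h,T+2h)$. List the events in
$(0,T)$ of radius less than $R_*+1$, with times $t_i$ and gradients $g_i$.
By Lemma~\ref{stat}, the Hessian $A(t)$ of the perturbed potential along the
trajectory can be written as
\begin{equation}\label{hess}
A=\sum_i\kappa_i\,g_i\otimes g_i\,\frac{\d}{\d t}{\bf1}_{t>t_i}+\dot B,\qquad
\|B\|_2\lesssim\delta^{-C},\quad\|B\|_\infty\lesssim\eta^{-C}K.
\end{equation}
The $L^2$ bound does not involve $\eta$, since $W_*$ contributes only
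$O(\eta^{-C}s^{1/5})$ to it. At a fixed distance from the strong events we have
$|B|\lesssim\eta^{-C}\Lambda$. The coefficients are
$$
\kappa_i=-\Big(\frac{2\pi}{|\ddot r_c|}\Big)^{1/2}
\Big[(K\chi_n+\Lambda\chi_*)\cos\theta+\sum_{j<n}K_j\chi_j\cos\theta_j\Big].
$$
Since $\chi_j\le\chi_n$ and $K_{n-1}\ll\eta K$, condition (T3) gives
\begin{equation}\label{kappa}
|\kappa_i|\gtrsim\eta(K\chi_n+\Lambda\chi_*)\gtrsim\eta^5\Lambda.
\end{equation}
The signs of the $\kappa_i$ will not matter. Put $b_i(\xi)=g_i\cdot\xi(t_i)$.

\begin{lemma}\label{jacobi}
The operator $-\partial_t^2-A\colon H^1_0(0,T)\to H^{-1}(0,T)$ is invertible,
and the solution of $-\ddot\xi-A\xi=f$ satisfies
\begin{equation}\label{apriori}
\|\xi\|_{H^1}+\sum_i|\kappa_ib_i(\xi)|\lesssim\eta^{-C}\|f\|_{H^{-1}}.
\end{equation}
Every Jacobi field with $\xi(0)=0$ satisfies
\begin{equation}\label{bvp}
\|\xi\|_{H^1}+\sum_i|\kappa_ib_i(\xi)|+\|\dot\xi+B\xi\|_\infty
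\lesssim\eta^{-C}|\xi(T)|.
\end{equation}
\end{lemma}

\begin{proof}
Let $I(\xi)=\int(|\dot\xi|^2-A\xi\cdot\xi)$ and
$$
J(\xi)=I(\xi)+\sum(\kappa_i+\lambda)b_i^2
=\int\big(|\dot\xi|^2+2B\xi\cdot\dot\xi\big)+\lambda\sum b_i^2.
$$
Write $\xi=\phi p+\zeta$ with $\zeta\perp p$. Since $g_i\perp p(t_i)$ and
$\ddot p=-Ap$, integration by parts gives
$$
J(\xi)=J(\zeta)+\int\big(|p|^2\dot\phi^2-4\dot\phi\,\dot p\cdot\zeta\big).
$$
By (T4),
$\|\zeta\|_\infty\lesssim\delta^{-2}(\tau^{1/2}\|\dot\zeta\|_2+\max|b_i|)$.
By (T1), $|p|\gtrsim\delta$. Since $\tau$ is a large power of $\delta$, a
choice $\lambda=\delta^{-C}$ therefore gives
$$
J(\xi)\ge\tfrac12\big(\|\dot\zeta\|_2^2+\|\dot\phi p\|_2^2\big)
\gtrsim\delta^C\|\xi\|_{H^1}^2.
$$
The form $J$ is also bounded by $\eta^{-C}$.

The equation for $\xi$ reads $J(\xi,\cdot)=f+\sum\sigma_ib_i(\cdot)$, where
$\sigma_i=(\kappa_i+\lambda)b_i(\xi)$. Testing with bumps of width $\eta/4$ at
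the $t_i$ gives $\sum|\sigma_i|\lesssim\eta^{-C}(\|\xi\|+\|f\|)$. Testing with
$\xi$ gives
$$
\delta^C\|\xi\|^2\lesssim\|f\|\|\xi\|+\sum\sigma_i^2/|\kappa_i+\lambda|.
$$
By \eqref{kappa} the last sum can be absorbed. This proves \eqref{apriori}, and
invertibility follows from the Fredholm alternative.

For \eqref{bvp}, subtract a bump supported in $[T-\eta/4,T]$ and apply
\eqref{apriori}. The function $\dot\xi+B\xi$ has derivative $B\dot\xi$ apart
from the jumps $-\kappa_ib_ig_i$, which gives the last term.
\end{proof}

Divide $X$ into cubes of side $s\Lambda^{1/2}$ and let $Q$ be the cube that
contains $q(T)$.

\begin{lemma}\label{cell}
With $q(0)$ fixed, the map $p(0)\mapsto q(T)$ has an inverse branch on $Q$
through $x$. We call its image a \emph{cell}. The cell lies in the shell, and
the following hold on it.
\begin{itemize}
\item[\rm(a)] At each passage near the ladder before time $T$, the point $y$ on
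a section varies by $O(s\Lambda^2)$, and the phase $\theta$ of a strong event
varies by $O(\Lambda/K)$.
\item[\rm(b)] The strong event that follows $T$ stays in $[T+h,T+2h)$.
\item[\rm(c)] The Jacobian of $p(0)\mapsto q(T)$ is constant up to a factor
$1+O(1/M)$.
\end{itemize}
\end{lemma}

\begin{proof}
Lift a segment in $Q$ from $q(T)$ by the inverse function theorem. Continue as
long as the positions on $[0,T]$ stay within $s^{9/10}$ of those of $x$, and
the radii of the listed events stay within $s\Lambda^{-1/3}$ of theirs. By
interpolation with the $C^{2,\alpha}$ bound, velocities then differ by
$O(s^{1/2})$ and accelerations by $O(s^{1/6})$. So the events persist, and the
hypotheses used for Lemma~\ref{jacobi} hold up to constant factors. By
\eqref{bvp} and \eqref{kappa}, the positions and $p(0)$ actually move by
$O(\eta^{-C}s\Lambda^{1/2})$, and the radii by
$O(\eta^{-C}s\Lambda^{1/2}/|\kappa_i|)=o(s\Lambda^{-1/3})$. Hence the lift
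extends over $Q$, and by (T5) it stays in the shell.

Near the ladder $|\kappa_i|\gtrsim\eta K$ at strong events, and
$|B|\lesssim\eta^{-C}\Lambda$ at the sections. Thus \eqref{bvp} gives (a).
It also shows that $p(T)$ varies by $O(Ks\Lambda)$. The time of the next event
therefore varies by $O(\eta^{-C}(Ks\Lambda+hs^{1/6}))=o(\eta h)$, and (T5)
gives (b).

For (c), let $A'$ be the Hessian along another trajectory of the cell. We claim
that
$$
A'-A=\sum_i\kappa_i'\,g_i\otimes g_i\,\frac{\d}{\d t}{\bf1}_{t>t_i}+\dot B',
\qquad|\kappa_i'|\le\Lambda^{-1/4}|\kappa_i|,\quad\|B'\|_2\le s^{1/25},
$$
with $\|B'\|_\infty\lesssim\eta^{-C}K$. Indeed, $V_0+w$ and the $W_j$ with
$s_j\ge s^{1/4}$ contribute $O(s^{2/5})$ to $A'-A$ pointwise. For the other
terms apply Lemma~\ref{stat} to both trajectories. The remainders are
$O(\eta^{-C}s^{1/20})$ in $L^2$, and moving the jumps to the times $t_i$ and
gradients $g_i$ costs $O(\eta^{-C}Ks^{1/4})$. The bound on $\kappa_i'$ follows
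from \eqref{kappa}, since the phases differ by at most $\Lambda^{-1/3}$.

The proof of \eqref{apriori} therefore applies to $A_\sigma=A+\sigma(A'-A)$ for
$0\le\sigma\le1$. Let $\Gamma_\sigma$ be the Dirichlet Green matrix. By
\eqref{apriori},
$|g_i\cdot\Gamma_\sigma(t_i,t_i)g_i|\lesssim\eta^{-C}/|\kappa_i|$. Arguing as
for \eqref{bvp} and using symmetry, $\Gamma_\sigma$ has Lipschitz constant
$O(\eta^{-C}K)$. Let $\Xi_\sigma$ be the matrix solution with $\Xi_\sigma(0)=0$
and $\dot\Xi_\sigma(0)={\rm Id}$. Variation of constants gives
$$
\Big|\frac{\d}{\d\sigma}\log|\det\Xi_\sigma(T)|\Big|
=\Big|\int_0^T{\rm tr}\big(\Gamma_\sigma(t,t)(A'-A)\big)\,\d t\Big|
\lesssim\eta^{-C}\big(\Lambda^{-1/4}+Ks^{1/25}\big),
$$
where we integrated the term $\dot B'$ by parts. This proves (c).
\end{proof}

Put $\ell=s\Lambda^3$. Call a function $\Theta(y,\theta)$ \emph{admissible} if
it is supported near the ladder, is $O(1)$, and has Lipschitz constants
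$O(1/\ell)$ in $y$ and $O(a/\ell)$ in $\theta$. Write
$\langle\Theta\rangle(y)$ for its mean over $\theta$.

\begin{proposition}\label{indep}
Let $|u|\le1$ be invariant under the flow of $H^s$. Let $\theta(y)$ be the phase
of a strong event of the ladder adjacent to the section $S_k$. Then for
admissible $\Theta$
$$
\Big|\int_{S_k}u\,\big[\Theta(y,\theta(y))-\langle\Theta\rangle(y)\big]\,\d\nu\Big|
\lesssim M^{-1/2}.
$$
\end{proposition}

\begin{proof}
We may assume that $\langle\Theta\rangle=0$ and, by time reversal, that the
event follows the section. Let $Z(x)$ be the sum of $\Theta(y,\theta)$ over the
passages of the trajectory of $x$ whose event occurs in $(1,M)$. There are
$O(M)$ terms. By invariance,
$\int uZ\,\d\mu_s=(M-1)\int u\Theta\,\d\nu$. It suffices to show that
$\int Z^2\,\d\mu_s\lesssim M$.

The diagonal terms of $Z^2$ contribute $O(M)$. For $T\in h\Z$, let $Z_T$ be the
sum of the off-diagonal terms whose later event lies in $[T+h,T+2h)$. Consider
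the cell of a typical point that has such a passage through the support of
$\Theta$. By Lemma~\ref{cell}(a), each earlier factor is constant on the cell
up to $O(1/\Lambda)$, and $y$ may be frozen in the later factor with the same
error. By Lemma~\ref{cell}(b), the later phase is
$r_c(q(T))/s\pm\pi/4+O(h^2/s)$. When $q(T)$ is uniform in $Q$, the law of
$r_c(q(T))/s$ modulo $2\pi$ is within $O(\Lambda^{-1/2})$ of uniform in total
variation. Together with Lemma~\ref{cell}(c), this shows that each product has
mean $O(1/M)$ on the cell. Hence $Z_T$ has mean $O(1)$ there.

For fixed $q(0)$ and $T$, two cells are equal or disjoint up to null sets,
because they are inverse branches over cubes of one grid. They cover the
typical points at which $Z_T\ne0$. By Lemma~\ref{cell}(b), a given point lies in
cells for $O(M)$ values of $T$. The cells therefore contribute $O(M)$ in total.
The remaining points contribute $O(M^2\cdot M^{-1})$ by Lemma~\ref{typical}.
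\end{proof}

\section{Regularity of invariant functions}\label{regsec}

Let $|u|\le1$ be invariant under the flow of $H^s$, and let $u_k$ be its
restriction to $S_k$. Define $\bar u_k(y)$ by averaging $u_k$ over the energies
of the shell and convolving in $y$ with an even mollifier $\varphi$ of radius
$a/\Lambda$.

We will use the following construction twice. A \emph{$j$-run} is the set of
sections in one of the intervals of (L2). Cover a section of a $j$-run by balls
$P$ of radius $a_j$ with bounded overlap. Discard those in which less than half
of the $\nu$-measure is typical. They have total measure $O(1/M)$. In each
remaining ball choose a typical point, and apply Lemma~\ref{trans}(a) along its
orbit through the run. Let $P_k\subset S_k$ be a ball of radius $Ca_j$ about
that orbit. For large $C$ it contains the images of the typical points of $P$.
The preimages of the typical points of $P_k$ lie within $O(a_j)$ of $P$.
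Since $\nu$ is preserved, the balls $P_k$ have bounded overlap for each $k$.

\begin{lemma}\label{gap}
If $\psi=\psi(y)$ is admissible, then
$|\int(u_k-\bar u_k)\psi\,\d\nu|\lesssim M^{-1/2}$.
\end{lemma}

\begin{proof}
Use the $n$-run that contains $S_k$, and split $\psi=\sum\psi_P$ by a partition
of unity. The integral equals $\int u_k\sum f_P\,\d\nu$, where
$f_P=\psi_P-\psi_P*\varphi$. Pull this integral back to an adjacent section by
$F$ or $F^{-1}$. By Lemma~\ref{trans}(a), each $f_P$ becomes
$f_P(Ly+a\sin\theta\,Y)+O(1/\Lambda)$ at typical points. The sum of these
functions is admissible. By Proposition~\ref{indep} we may replace them by their
means over $\theta$, with error $O(M^{-1/2})$.

Repeat this step, going first to one end of the run and then to the other. Up
to an affine change of variables, $f_P$ becomes $f_P*\lambda_P$, where
$\lambda_P$ is the law of a sum $a\sum\sin\theta^{(i)}Y_i$ with independent
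uniform phases. By (L2) the $Y_i$ contain a basis, uniformly in $P$ and $s$.
The arcsine density has $L^1$ modulus of continuity $O(t^{1/2})$. Hence
$\|\lambda_P-\lambda_P*\varphi\|_1\lesssim\Lambda^{-1/2}$, and so
$|f_P*\lambda_P|\lesssim\Lambda^{-1/2}$.
\end{proof}

\begin{lemma}\label{almost}
Near the ladder, $\int|\bar u_{k+1}\circ F-\bar u_k|\,\d\nu\lesssim M^{-1/4}$.
\end{lemma}

\begin{proof}
Let $\chi\ge0$ be a fixed smooth cutoff on $S_k$ and put
$\psi=\chi\cdot(\bar u_{k+1}\circ F)$. The function $\bar u_{k+1}$ has Lipschitz
constant $O(\Lambda/a)$. So Lemma~\ref{trans}(b) gives, for typical points,
$$
|\psi(y)-\psi(y')|\lesssim|y-y'|/\ell+\Lambda|\theta(y)-\theta(y')|+\Lambda^{-7}.
$$
For $|y-y'|>a$ this is trivial. By inf-convolution there is an admissible
$\Theta$ with $\psi(y)=\Theta(y,\theta(y))+O(\Lambda^{-7})$ at typical points.
In the same way $\chi\circ F^{-1}$ is within $O(1/\Lambda)$ of an admissible
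function of $y$ at typical points.

Write $\approx$ for equality up to $O(M^{-1/2})$. Using
Proposition~\ref{indep}, then Lemma~\ref{gap}, and then
Proposition~\ref{indep} for the constant function, we get
$$
\int u_k\psi\approx\int u_k\langle\Theta\rangle
\approx\int\bar u_k\langle\Theta\rangle
\approx\int\chi\,\bar u_k\,(\bar u_{k+1}\circ F).
$$
On the other hand, invariance and Lemma~\ref{gap} give
$$
\int u_k\psi=\int u_{k+1}\,(\chi\circ F^{-1})\,\bar u_{k+1}
\approx\int\chi\,(\bar u_{k+1}\circ F)^2.
$$
The same argument for $F^{-1}$ gives
$\int\chi\,\bar u_k(\bar u_{k+1}\circ F)\approx\int\chi\,\bar u_k^2$. Therefore
$\int\chi\,(\bar u_{k+1}\circ F-\bar u_k)^2\approx0$.
\end{proof}

Say that $u$ is \emph{$\rho$-regular} if, near the ladder,
$$
\int|\bar u_k(y+y')-\bar u_k(y)|\,\d y\lesssim M^{-1/4}
\qquad\hbox{for all $k$ and all}\quad|y'|\le\rho.
$$
The Lipschitz bound on $\bar u_k$ shows that $u$ is $\rho_n$-regular.

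\begin{lemma}\label{step}
If $u$ is $\rho_j$-regular, then it is $a_j$-regular.
\end{lemma}

\begin{proof}
Fix a $j$-run and the balls $P_k$. For each transition in the run put
$$
e_{P,k}=\int_{P_k}\int_0^{2\pi}
|\bar u_{k+1}(Ly+a_j\sin\vartheta\,Y)-\bar u_k(y)|\,\d\vartheta\,\d y .
$$
We claim that $\sum_Pe_{P,k}\lesssim M^{-1/4}$.

If $j=n$, multiply the integrands by cutoffs at scale $a$ and sum over $P$. The
result is admissible. By Proposition~\ref{indep} for the constant function we may
replace $\vartheta$ by $\theta(y)$, and the claim follows from
Lemmas~\ref{trans}(a) and~\ref{almost}.

If $j<n$, mollify each $\bar u_k$ at scale $s_j$. By hypothesis this changes it
by $O(M^{-1/4})$ in $L^1$. Moreover, the oscillation $o_k(y)$ of the mollified
function on the ball of radius $Cs_j$ about $y$ has integral $O(M^{-1/4})$. So it
suffices to prove the claim for the mollified functions. Divide $P_k$ into cubes
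whose side is a large multiple of $s_j$, and the circle into arcs of length about
$1/K_j$. For a given cube and arc, the affine phase of Lemma~\ref{trans}(a) lies
in the arc on a subset of the cube of relative measure $\gtrsim1/K_j$. If $y$ is
a typical point of that subset, the integrand on the whole product of the cube
and the arc is at most
$$
|\bar u_{k+1}(Fy)-\bar u_k(y)|+o_k(y)+o_{k+1}(Fy).
$$
If $y$ is not typical we use the bound $2$. Average over the subset and the
energy, and sum over arcs, cubes and balls. The claim follows from
Lemma~\ref{almost} and the invariance of $\nu$.

In the rest of the proof, norms are $L^1$ norms on balls of radius $Ca_j$, with
$C$ decreasing finitely many times. The law of $a_j\sin\vartheta$ has density at
least $1/(\pi a_j)$ on $[-a_j,a_j]$. Hence the mean of
$\|\bar u_{k+1}(L\cdot+tY)-\bar u_k\|$ over $|t|\le a_j$ is $O(e_{P,k})$.
Comparing $t$ with $t+t'$ and averaging over $t$ gives
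$$
\|\bar u_{k+1}(\cdot+t'Y)-\bar u_{k+1}\|\lesssim e_{P,k}\quad(|t'|\le a_j),
\qquad\hbox{and then}\qquad
\|\bar u_{k+1}\circ L-\bar u_k\|\lesssim e_{P,k}.
$$
The second estimate transports the first to every section of the run. By (L2)
the transported vectors $Y$ contain a basis, uniformly in $P$ and $s$. Therefore
$\|\bar u_k(\cdot+y')-\bar u_k\|\lesssim\sum_ie_{P,i}$ for all $|y'|\le a_j$.
Sum over $P$. Every section belongs to a $j$-run and can serve as the one that we
cover, so the lemma follows.
\end{proof}

\begin{proposition}\label{limit}
Let $|u^s|\le1$ be invariant under the flow of $H^s$, and suppose that
$u^s\mu_s\to u\mu$ weakly along a sequence $s\to0$. Then $u$ is almost everywhere
constant on each component of $\OO_R$.
\end{proposition}

\begin{proof}
Fix a ladder. Since $a_j=\rho_{j-1}$ for $j\ge2$, repeated use of
Lemma~\ref{step} shows that $u^s$ is $a_1$-regular. Divide a fixed small
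translation into $O(1/a_1)$ steps. It changes $\bar u_k^s$ by $O(M^{-1/4}/a_1)$
in $L^1$, which tends to zero by \eqref{choosen}. Thus every weak limit of the
energy averages of $u_k^s$ is constant near the ladder. The perturbed flows
converge uniformly on bounded time intervals. Hence $u$ is constant on a flow box
about the ladder and is invariant under $\Phi_t$. It is therefore locally
constant on $\OO_R$.
\end{proof}

\section{Residual ergodicity}\label{bairesec}

Both parts of Theorem~\ref{main} now follow from one category principle. If a
nonnegative upper semicontinuous function on a Baire space is less than $\sigma$
on a dense set for each $\sigma>0$, then it vanishes on a residual set. Its use
for uniqueness goes back to Orlicz \cite{Or}. For ergodicity see \cite{OU} and
\cite[Section 1.1]{TL}.

\begin{proof}[Proof of Theorem~\ref{main}]
It suffices to treat one $N$. Every solution conserves energy, so it avoids
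collisions and is global. Fix an integer $k$. Consider the pairs $(w,x)$ with
$H_w(x)\le k$ for which two solutions from $x$ differ by at least $1/k$ somewhere
on $[-k,k]$. By the Arzel\`a--Ascoli theorem this set is closed, and the measure
of its slice is upper semicontinuous in $w$. The slice is empty when $w$ is smooth
and compactly supported. Hence the set $\W_0$ of potentials with almost everywhere
uniqueness is residual. If $w'\to w$ in $\W_0$, the flows converge almost
everywhere, by the same compactness. In particular they preserve Lebesgue measure,
which proves (i).

Fix a closed ball $P$ of configurations, rational numbers $E_1<E_2$, and a
continuous function $f(q,\omega)$ supported over $P$ with
$\int f\,\d q\,\d\omega=0$. For $w$ in the open subset of $\W_0$ on which
$\max_PU_w<E_1$, put
$$
\psi_w=f(q,\omega)\,|p|^{2-D}\,{\bf1}_{[E_1,E_2]}(H_w).
$$
Let $\psi_w^*$ be the orthogonal projection of $\psi_w$ onto the functions
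invariant under the flow $\Phi^w_t$. By the mean ergodic theorem,
$$
\mathscr E(w):=\|\psi_w^*\|_2^2=\int\psi_w^*\psi_w
=\inf_{T>0}\Big\|\frac1T\int_0^T\psi_w\circ\Phi^w_t\,\d t\Big\|_2^2 .
$$
This is an infimum of continuous functions of $w$, so $\mathscr E$ is upper
semicontinuous.

Let $w$ be as in Section~\ref{turnsec}. Then $w+W^s\in\W_0$, and the functions
$u^s=\psi^*_{w+W^s}$ are uniformly bounded. By Fubini's theorem,
$$
\mathscr E(w+W^s)=\int_{E_1}^{E_2}\Big(\int u^sf\,|p|^{2-D}\,\d\mu_s\Big)\d E+o(1),
$$
where $\mu_s$ is the measure on the shell at $E$. Almost every $E$ is regular. For
such $E$ let $\Sigma'$ be the component of $\Sigma$ over $P$. Since $f$ has mean
zero, Proposition~\ref{limit} shows that every limit point of the inner integral
as $s\to0$ is at most $C\Delta(R)$ in absolute value, with $C$ independent of $R$.
The integer $n$ does not depend on $E$. So Proposition~\ref{ladders} and Fatou's
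lemma give
$$
\lim_{R_0\to\infty}\ \limsup_{R_1\to\infty}\cdots\limsup_{R_n\to\infty}\
\limsup_{s\to0}\ \mathscr E(w+W^s)=0.
$$
Since $W^s\to0$, each set $\{\mathscr E<\sigma\}$ is dense. Therefore
$\mathscr E$ vanishes on a residual subset of its domain.

Let $P$ range over a countable base, $E_1$ and $E_2$ over the rationals, and $f$
over a countable dense set. Removing the corresponding meager sets from $\W_0$
leaves a residual set $\W_*$. Let $w\in\W_*$ and let $u$ be a bounded invariant
function. Then $\int_{E_1}^{E_2}\!\int uf\,\d q\,\d\omega\,\d E=0$ for all
permitted choices. Hence for almost every $E$ the function $u$ is constant over
each $P\subset\{U_w<E\}$, and so over each component. Applying this to the time
averages of a countable dense set of compactly supported continuous functions
proves (ii).
\end{proof}

We close with three remarks on the scope of the result. First, the restriction
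$\beta<1/2$ is what makes the kicks larger than the wavelength. We do not claim
that it is sharp, and the theorem does not answer the question in \cite{LM} for
smooth potentials. Second, the distant periodic images supply the events that
span, so the proof does not cover potentials of a prescribed finite range. Third,
the size of the box is immaterial by scaling, and one residual set serves any
countable family of boxes.

\section*{Appendix A}

Here we prove Lemma~\ref{typical}. We use two facts. First, if every trajectory
with a certain defect spends time at least $t$ in a set $S$, then by invariance
the defect has measure $O(M\mu_s(S)/t)$. Second, $D\ge d+2$. So for fixed $q$ and
energy, any $d$ orthonormal coordinates of $p$ have a bounded joint density under
$|p|^{D-2}\d\omega$. The estimates below use only the H\"older bound on the force.
Each total is $O(1/M)$ by \eqref{params}.

\medskip\noindent{\it Condition\/} (T1).
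Since $d\ge3$, the function $|v_{ij}\wedge v_{ik}|^{-3/2}$ is integrable on the
unit sphere, and hence uniformly for $\mu_s$. Take
$S=\{|v_{ij}\wedge v_{ik}|<2\delta\}$ and $t$ comparable to $\delta$. The defect
has measure $O(M\delta^{1/2})$.

\medskip\noindent{\it Condition\/} (T2).
For fixed $q$, $\dot r_c$ is the radial component of $v=v_{ij}$, and $\ddot r_c$
equals $|v_\perp|^2/r_c$ plus a constant. Since $d-1\ge2$, the set
$\{|\dot r_c|<\sigma_1,\ |\ddot r_c|<\sigma_2\}$ has measure
$O(r_c\sigma_1\sigma_2)$. If $|\dot r_c|+|\ddot r_c|<\eta$ at some time, then for
a time $t=\eta^{2/3}$ we have $\ddot r_c=O(t^\alpha)$ and
$\dot r_c=O(t^{1+\alpha})$. The defect has measure
$O(MR_*^Ct^{2\alpha})=O(MR_*^C\eta^{1/2})$. For radii up to $R_n+1$ and threshold
$\delta$ the same argument gives $O(M\delta^{1/2})$.

\medskip\noindent{\it Conditions\/} (T3) {\it and\/} (T5).
Two events with the same label within time $\eta$ violate (T2). For different
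labels, both $\dot r_c$ and $\dot r_{c'}$ are $O(\eta)$ for a time $\eta$. For
fixed $q$ this has measure $O(\eta^2/|g\wedge g'|)$. For different pairs
$|g\wedge g'|\gtrsim1$. For the same pair $|g\wedge g'|\gtrsim R_*^{-2}b$, where
$b$ is the distance from $\pi_{ij}q$ to the line through $z$ and $z'$, and $1/b$
is locally integrable because $d\ge3$. The defect has measure $O(MR_*^C\eta)$.

Near each event $|\dot r_c|\lesssim t$ for a time $t$. Letting $t\to0$, we see
that the mean number of events with time in an open set $I$ and radius in an open
set $I'\subset(0,R_*+3)$ is $O(R_*^C|I||I'|)$. The remaining conditions on events
in (T3) and (T5) exclude sets of times or of radii of relative measure $O(\eta)$.
They therefore fail on a set of measure $O(MR_*^C\eta)$. The condition on the
energy excludes measure $O(\eta)$.

\medskip\noindent{\it Condition\/} (T4).
Assume (T1) and put $k=\tau^{-3}$. Outside a set of measure $O(M/(\tau k))$, at
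every time $t\in(\tau/2)\Z$ in our interval and for every pair, we have
$|z\cdot v|\ge k^{-d-1}$ for all $z\in\Z^d$ with $0<|z|_\infty\le k$. By the
pigeonhole principle one such vector $z_0$ satisfies $|z_0\cdot v|\lesssim k^{-2}$.

Let $x,v$ be the relative position and velocity of the pair at time $t$, and
$x',v'$ those at time $t+\tau/2$. Let $b$ be the component of $v'-v$ orthogonal to
$v$. Choose uniformly independent unit vectors $e_1,\dots,e_{d-1}\perp v$ with
$e_l\cdot b\ge|b|/2$. Start from a lattice point near $x-\frac12R_*e_l$ and add a
multiple of $z_0$. This gives $z\in\Z^d$ with
$$
x-z=\tfrac12R_*e_l+O(k^{d+2}),\qquad-\tau^2<(x-z)\cdot v<0.
$$
Then $(x-z)\cdot b\ge0$, and so
$$
(x'-z)\cdot v'\ge(x'-x)\cdot v'-O(\tau^2)=\tfrac12\tau|v|^2-O(\tau^2)>0.
$$
Hence there is an event in $(t,t+\tau/2)$ with radius less than $R_*$ and
gradient $\pi_{ij}^Te_l+O(\tau)$.

Finally, suppose that a unit vector $\zeta$ has $|g\cdot\zeta|<\delta^2$ for all
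these events. Then $\pi_{ij}\zeta=\phi_{ij}v_{ij}+O(\delta^2)$ for some scalars
$\phi_{ij}$. Summing around triangles and using (T1) shows that the $\phi_{ij}$
differ by $O(\delta)$. So $\zeta$ is within $O(\delta)$ of a multiple of $p(t)$,
and it cannot be orthogonal to $p$ at any time within $\tau$ of $t$. This proves
(T4).

\end{document}
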